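\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{mathpazo}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks, linkcolor=blue, citecolor=red]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\def\bP{\mathbf{P}}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\KK{\mathbb{K}}
\def\OO{\mathbb{O}}
\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}

\begin{document}

\title{GIT stability of Hilbert points and stability thresholds of complete intersections}
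\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The leading forms of sections of a polarization at a point $p$ of a manifold define a sequence of Hilbert points for the special linear group of the tangent space. We prove that, at a very general point, these Hilbert points are asymptotically semistable if and only if the blow-up of $p$ computes the local stability threshold. For complete intersections, we bound their Hilbert--Mumford weights by the Chow weights of the polar forms. As a consequence, we determine the exact stability threshold of a general Fano complete intersection of fixed codimension, large dimension, and index at least two, other than an intersection of quadrics. We also find all divisors that compute it.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fedorchuk \cite{Fed} showed that the GIT semistability of a form is detected by a Hilbert point built from its first derivatives. We show that Hilbert points built from derivatives of all orders can determine the stability threshold $\delta$, the invariant that governs K-stability. Write $H_m=1+\frac12+\dots+\frac1m$.

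\begin{theorem}\label{T:main}
For every $c\geq 1$ there is an integer $n_0(c)$ with the following property. Let $X\subset \bP^{n+c}$ be a general complete intersection of dimension $n\geq n_0(c)$ and degrees $2\leq d_1\leq\dots\leq d_c$. Assume that $d_c\geq 3$ and that the Fano index $\iota=n+c+1-\sum d_a$ is at least $2$. Then for every $p\in X$,
\[
\delta(X)=\delta_p(X)=\frac{n(n+1)}{\iota\,\bigl(n+H_{d_1-1}+\dots+H_{d_c-1}\bigr)}.
\]
A prime divisor over $X$ computes $\delta(X)$ if and only if it is the exceptional divisor of the blow-up of a point.
\end{theorem}

The bound $n_0(c)$ is independent of the degrees. In particular, a general hypersurface of degree $d$ in $\bP^{n+1}$ satisfies
\[
\delta(X)=\frac{n(n+1)}{(n+2-d)(n+H_{d-1})}
\]
for all but finitely many pairs $(n,d)$ with $3\leq d\leq n$.

Theorem \ref{T:main} rests on a criterion valid for all polarized manifolds. Its terms are defined in \S\ref{S:hilbert}.

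\begin{theorem}\label{T:criterion}
Let $L$ be an ample line bundle on a smooth projective variety $X$, and let $p$ be an ordinary point, for instance a very general one. Then the exceptional divisor $E_p$ of the blow-up of $p$ computes $\delta_p(L)$ if and only if the Hilbert points of $(X,L)$ at $p$ are asymptotically semistable. If they are asymptotically stable, then no other divisor computes $\delta_p(L)$.
\end{theorem}

\subsubsection*{Notation}
The ground field is $\CC$. We write $\KK$ for the field of Puiseux series in $t$, with $\val(t)=1$, and $\OO$ for its valuation ring. The resultant is normalized to be $1$ on pure powers of the variables.

\subsection{Stability thresholds}
Let $X$ be smooth and projective of dimension $n$, and let $L$ be ample. Set $R_q=H^0(X,qL)$ and $N_q=\dim R_q$. For a divisorial valuation $v$, let $A(v)$ be its log discrepancy and let
\[
S(v)=\lim_{q\to\infty}\frac{1}{qN_q}\max\Bigl\{\sum v(s_i)\ \Bigm|\ s_1,\dots,s_{N_q}\text{ is a basis of }R_q\Bigr\}.
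\]
The \textbf{stability threshold} $\delta(L)$ is the infimum of $A(E)/S(E)$ over prime divisors $E$ over $X$. The local threshold $\delta_p(L)$ is the infimum over those $E$ whose center contains $p$. For Fano $X$, one writes $\delta(X)=\delta(-K_X)$ and $\delta_p(X)=\delta_p(-K_X)$. Then $X$ is K-semistable exactly when $\delta(X)\geq1$, and uniformly K-stable exactly when $\delta(X)>1$ \cite{FO,BJ}.

General Fano complete intersections, apart from linear spaces and quadrics, were recently proved to be K-stable by Campo, DeVleming, and Duarte Guerreiro \cite{CDG}. Exact values of $\delta$ are known mostly in small dimension or in the presence of a large automorphism group. The work closest to ours is that of Abban and Zhuang. They computed $\delta_p$ at all points of cubic surfaces and, assuming K-semistability in lower dimension, at generalized Eckardt points of hypersurfaces \cite{AZ1}. They also obtained lower bounds from Seshadri constants, and their argument on surfaces uses the linear series induced on $E_p$ \cite{AZ2}. To our knowledge, the value of $\delta$ was not known for any of the varieties in Theorem \ref{T:main}.

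\subsection{Hilbert points of fundamental forms}\label{S:hilbert}
Fix $p\in X$, and put $V=\fm_p/\fm_p^2$ and $T=V^\vee$. Trivialize $L$ near $p$. The leading forms of the sections in $R_q$ span a graded subspace
\[
M_q(p)=\bigoplus_k M_{q,k}(p)\subset \bigoplus_k\Sym^kV
\]
of dimension $N_q$. Its summands are the projective fundamental forms of $|qL|$. We call $M_q(p)$, viewed in a product of Grassmannians, the \textbf{$q^{th}$ Hilbert point of $(X,L)$ at $p$}. The point $p$ is \textbf{ordinary} if each of the functions $x\mapsto\dim M_{q,k}(x)$ is constant in some neighborhood of $p$.

A \emph{weighted basis} $\mu$ is a basis $y_1,\dots,y_n$ of $V$ with rational weights $\mu_1\leq\dots\leq\mu_n$. Let $\bar\mu$ be their mean, and let $w_\mu(M_q(p))$ be the least weight of a non-zero Pl\"ucker coordinate of $M_q(p)$ in the monomial basis. The limit
\[
w_\mu(p)=\lim_{q\to\infty}\frac{w_\mu(M_q(p))}{qN_q}
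\]
exists (see \S\ref{S:initial}). Adding $1$ to all weights adds $S(E_p)$ to $w_\mu(p)$. Thus the limit of the Hilbert--Mumford inequalities for $\SL(V)$ takes the following form.

\begin{definition}
The Hilbert points at $p$ are \textbf{asymptotically semistable} if $w_\mu(p)\leq\bar\mu\,S(E_p)$ for every $\mu$. They are \textbf{asymptotically stable} if, in addition, the inequality is strict whenever $\mu_1<\mu_n$.
\end{definition}

\subsection{Polar forms and their Chow points}\label{S:polar}
Now let $X\subset\bP^{n+c}$ be a smooth Fano complete intersection of degrees $d_a\geq2$, and let $L=\cO_X(1)$. In an affine chart, expand the equations at $p$ into homogeneous parts, $f_a=f_{a,1}+\dots+f_{a,d_a}$. The \textbf{polar forms} at $p$ are the restrictions $f_{a,j}|_T$ with $j\geq2$. There are $r=\sum(d_a-1)=n+1-\iota$ of them. List them as $g_1,\dots,g_r$, with degrees $j_1\leq\dots\leq j_r$, and set
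\[
Z_i=\{g_1=\dots=g_i=0\}\subset T,\qquad D_i=j_1\cdots j_i,\qquad \epsilon_i=\frac{j_i}{j_i-1}.
\]
For $i>r$, put $\epsilon_i=1$. Finally, let $a_i=\epsilon_i-\epsilon_{i+1}\geq 0$.

We call $p$ \textbf{regular} if $g_1,\dots,g_r$ is a regular sequence. Since $Z_r$ is the union of the lines on $X$ through $p$, this is an open condition.

For $v_1,\dots,v_i\in T$, let $\rho_i(v_1,\dots,v_i)$ be the resultant of the forms $g_k(x_1v_1+\dots+x_iv_i)$, $k\leq i$. At a regular point, $\rho_i$ is the Chow form of the complete intersection $\bP Z_i$, and it has degree $D_i$ in each vector. Given $\mu$, assign the weight $\mu_b$ to the $y_b$-coordinate of each vector. The \textbf{Chow weight} $h_i(\mu)$ is $1/D_i$ times the least weight of a monomial of $\rho_i$.

\begin{theorem}\label{T:chow}
A regular point $p$ is ordinary, and $(n+1)S(E_p)=n+\sum_aH_{d_a-1}$. For every weighted basis $\mu$,
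\[
(n+1)\bigl(w_\mu(p)-\bar\mu\,S(E_p)\bigr)\leq\sum_{i=1}^r a_i\bigl(h_i(\mu)-i\bar\mu\bigr).
\]
\end{theorem}

\begin{theorem}\label{T:general}
Let $X$ be as in Theorem \ref{T:main}. Then every $p\in X$ is regular, and $\sum a_i(h_i(\mu)-i\bar\mu)<0$ for every weighted basis at $p$ with $\mu_1<\mu_n$.
\end{theorem}

An individual Chow point can be unstable. For a hypersurface, the quadric $g_1$ degenerates along the Hessian divisor. Theorem \ref{T:general} says that the higher polar forms compensate for this.

\begin{proof}[Proof of Theorem \ref{T:main}]
By Theorems \ref{T:chow} and \ref{T:general}, every point is ordinary and has asymptotically stable Hilbert points. By Theorem \ref{T:criterion}, $\delta_p(L)=n/S(E_p)$, and only $E_p$ computes it. This number is independent of $p$, and $\delta_p(X)=\delta_p(L)/\iota$.
\end{proof}

Theorems \ref{T:criterion}, \ref{T:chow}, and \ref{T:general} are proved in Sections \ref{S:criterion}, \ref{S:chow}, and \ref{S:general}, respectively.

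\begin{remark}
We make no attempt to optimize $n_0(c)$, and we do not address the K-stability of all smooth complete intersections. For $\iota=1$, the same proof gives the formula for $\delta_p(X)$ at the points lying on no line, but it does not determine $\delta(X)$.
\end{remark}

\section{Semistability and the local stability threshold}\label{S:criterion}

\subsection{Initial monomials}\label{S:initial}
Fix a weighted basis $\mu$. Order the monomials by degree, then by weight, then lexicographically. Let $\Gamma_q\subset\NN^n$ be the set of exponents of the initial (that is, smallest) monomials of the non-zero sections in $R_q$. As in \cite[\S3.1]{Fed},
\[
\#\Gamma_q=N_q,\qquad w_\mu(M_q(p))=\sum_{\alpha\in\Gamma_q}\mu\cdot\alpha .
\]
The second number depends only on the weights and on the flag $\langle y_n\rangle\subset\langle y_n,y_{n-1}\rangle\subset\cdots$.

The sets $\Gamma_q$ form a graded semigroup. It generates $\mathbb Z^{n+1}$, and $|\alpha|=O(q)$ on $\Gamma_q$. We use two standard facts about such semigroups. First, the sets $\Gamma_q/q$ equidistribute in a convex body \cite[Th\'eor\`eme 1.12]{Bou}, so $w_\mu(p)$ exists. Second, given $\eta>0$, there is a $q_0$ such that the $k$-fold sumset of $\Gamma_{q_0}$ has at least $(1-\eta)N_{kq_0}$ elements for $k\gg0$ \cite[Proposition 3.1]{LM}.

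\subsection{The Wronskian inequality}
The next result replaces an arbitrary divisor over $X$ by a one-parameter subgroup acting on $V$. The tool is a generalized Wronskian. Such determinants are classical in Diophantine approximation, and their relation to GIT in that setting is studied in \cite{Mac}.

\begin{prop}\label{P:wronskian}
Let $p$ be an ordinary point, and let $E$ be a prime divisor over $X$ whose center contains $p$. Then there is a weighted basis $\mu$ of $V$ such that
\[
\mu_1+\dots+\mu_n=A(E)\qquad\text{and}\qquad S(E)\leq w_\mu(p).
\]
Moreover, $\mu_1<\mu_n$ unless $E=E_p$.
\end{prop}

\begin{proof}
Realize $E$ on a smooth projective model $\pi\colon Y\to X$. Put $\cO=\cO_{Y,E}$, $K=\CC(X)$, and $v=\ord_E$. Near a general point of $E$, choose \'etale coordinates $t,u_2,\dots,u_n$ with $E=\{t=0\}$. Consider the $\cO$-lattices
\[
\Omega=\pi^*\Omega_X\otimes\cO\ \subset\ \Omega^{\log}=\langle dt/t,du_2,\dots,du_n\rangle.
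\]
The colength of this inclusion is $A(E)$. So there are a basis $\omega_1,\dots,\omega_n$ of $\Omega$ and integers $0\leq\mu_1\leq\dots\leq\mu_n$, with sum $A(E)$, such that the $t^{-\mu_i}\omega_i$ form a basis of $\Omega^{\log}$.

The reductions of the $\omega_i$ modulo $t$ define a $\CC(E)$-point $\xi$ of the flag bundle of $\Omega_X$. It lies over the generic point of the center of $E$. By properness, $\xi$ specializes to a flag in $V$. Choose a basis of $V$ adapted to this flag and give it the weights $\mu_i$. This choice does not involve $q$.

Fix $q$ and a basis $s_1,\dots,s_N$ of $R_q$. Since $p$ is ordinary, the jet evaluation maps of $R_q\otimes\cO_X$ have constant rank near $p$. Their kernels filter $R_q\otimes\cO_X$. The graded pieces are subbundles of $\Sym^k\Omega_X$ with fibers $M_{q,k}(x)$. Hence $s_1\wedge\dots\wedge s_N$ determines an element
\[
W\in\textstyle\bigwedge^N\Sym\Omega,
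\]
whose reduction modulo $t$ is a non-zero Pl\"ucker vector of $M_q$ at $\xi$. Let $v^{\log}(W)$ be the least valuation of a coordinate of $W$ with respect to the lattice $\bigwedge^N\Sym\Omega^{\log}$. We claim that
\begin{equation}\label{E:sandwich}
\sum_{i=1}^N v(s_i)\ \leq\ v^{\log}(W)\ \leq\ w_\mu(M_q(p)).
\end{equation}

The least weight of a non-zero Pl\"ucker coordinate can only increase under specialization. So some wedge of monomials in the $\omega_i$, of weight $w\leq w_\mu(M_q(p))$, occurs in $W$ with a unit coefficient. In the basis $t^{-\mu_i}\omega_i$, this coefficient has valuation $w$. This proves the second inequality.

For the first, expand the $s_i$ at the tautological $K$-point of $X_K$. Use the formal coordinates $z_i$ given by $t\mapsto t(1+z_1)$ and $u_i\mapsto u_i+z_i$. Their differentials are the chosen basis of $\Omega^{\log}$. The expansion of a function $f\in K$ is
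\[
\sum_\alpha\frac{1}{\alpha!}\bigl(t^{\alpha_1}\partial_t^{\alpha_1}\partial_{u_2}^{\alpha_2}\cdots\partial_{u_n}^{\alpha_n}f\bigr)z^\alpha ,
\]
and every coefficient has valuation at least $v(f)$. A non-zero coordinate of $W$ corresponds to a choice of $\dim M_{q,k}$ monomials in each degree $k$. It equals the corresponding maximal minor of the matrix of Taylor coefficients of $s_1,\dots,s_N$. Indeed, an element of $\SL_N(K)$ carries the $s_i$ to a basis adapted to the order of vanishing, and in that basis the minor is block triangular. Every such minor has valuation at least $\sum v(s_i)$. This proves \eqref{E:sandwich}, and letting $q\to\infty$ gives $S(E)\leq w_\mu(p)$.

Finally, suppose that all $\mu_i$ equal $a=A(E)/n>0$. Then $df\in t^a\Omega^{\log}$ for every $f\in\cO_{X,p}$. So each such $f$ is constant on $E$, and the center of $E$ is $p$. For $f\in\fm_p$, we get $v(f)=v(t\partial_tf)\geq a$. On the blow-up $\widetilde X$ of $p$,
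\[
na=A_{\widetilde X}(E)+(n-1)v(\fm_p)\geq n\,v(\fm_p)\geq na .
\]
Thus $E$ has log discrepancy $0$ with respect to the plt pair $(\widetilde X,E_p)$, so $E=E_p$.
\end{proof}

\subsection{Proof of Theorem \ref{T:criterion}}
Assume asymptotic semistability. For every $E$ whose center contains $p$, Proposition \ref{P:wronskian} gives
\[
S(E)\leq w_\mu(p)\leq\frac{A(E)}{n}\,S(E_p).
\]
Since $A(E_p)=n$, the divisor $E_p$ computes $\delta_p(L)$. In the stable case, the second inequality is strict for $E\neq E_p$.

Conversely, suppose that $w_\mu(p)>0$ for some $\mu$ with $\bar\mu=0$. Lift the $y_i$ to local coordinates. For small rational $\tau>0$, let $v_\tau$ be the monomial valuation with weights $1+\tau\mu_i$. It is divisorial, and $A(v_\tau)=n$. It suffices to show that $S(v_\tau)>S(E_p)$.

Choose $C$ with $|\alpha|\max_i|\mu_i|\leq Cq$ on $\Gamma_q$. Choose $\eta>0$ with $2C\eta<w_\mu(p)$, and let $q_0$ be as in \S\ref{S:initial}. Take a basis of $R_{q_0}$ with distinct initial monomials. If $\tau$ is small, each member $s$ of this basis satisfies
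\[
v_\tau(s)=|\alpha|+\tau\,\mu\cdot\alpha,
\]
where $y^\alpha$ is its initial monomial. Products of members satisfy the same equality. An arbitrary $s\in R_q$ with initial monomial $y^\alpha$ satisfies
\[
v_\tau(s)\geq|\alpha|-\tau Cq\geq|\alpha|+\tau\,\mu\cdot\alpha-2\tau Cq .
\]
For $q=kq_0\gg0$, choose a basis of $R_q$ with distinct initial monomials, in which at least $(1-\eta)N_q$ members are such products. Summing over this basis and passing to the limit gives
\[
S(v_\tau)\geq S(E_p)+\tau\bigl(w_\mu(p)-2C\eta\bigr)>S(E_p).
\]
This finishes the proof. \qed

\section{Hilbert points and Chow points of the polar forms}\label{S:chow}

\subsection{A basis of the fundamental forms}
Let $p$ be a regular point. Complete the polar forms to a regular sequence $g_1,\dots,g_n$ by linear forms, so that $j_i=1$ for $i>r$. Extend the definitions of $D_i$, $\rho_i$, and $h_i$ to all $i\leq n$. Let $B$ be a set of forms giving a basis of the Artinian algebra $\Sym V/(g_1,\dots,g_n)$. The products $mg^\beta$, with $m\in B$ and $\beta\in\NN^n$, form a basis of $\Sym V$.

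\begin{lemma}\label{L:basis}
The space $M_q(p)$ has as a basis the products $mg^\beta$ with
\begin{equation}\label{E:cost}
\deg m+\sum_{i=1}^n j_i\beta_i/\epsilon_i\leq q .
\end{equation}
\end{lemma}

\begin{proof}
We use Pukhlikov's hypertangent divisors \cite{Puk}. On $X$, the polynomial $f_{a,1}+\dots+f_{a,j-1}$ equals $-(f_{a,j}+\dots+f_{a,d_a})$. So $g_i\in M_{j_i-1}(p)$ for $i\leq r$. Constants and linear forms lie in $M_1(p)$, and $M_qM_{q'}\subset M_{q+q'}$. Hence the products satisfying \eqref{E:cost} lie in $M_q(p)$. Their number has the generating function
\[
\frac{1}{(1-z)^{n+1}}\prod_{i=1}^r\frac{1-z^{j_i}}{1-z^{j_i-1}}=\frac{\prod_a(1-z^{d_a})}{(1-z)^{n+c+1}}=\sum_q N_qz^q .\qedhere
\]
\end{proof}

Equivalently, $M_{q,k}(p)=(I^{k-q})_k$, where $I=(g_1,\dots,g_r)$ and non-positive powers of $I$ are the unit ideal. So the fundamental forms are Hilbert points of the powers of a complete intersection ideal.

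\subsection{Determinants and resultants}
Give $\KK[x_1,\dots,x_n]$ and its exterior powers the valuation defined as the least valuation of a coefficient in the monomial basis. For a finite set $\Sigma$ of polynomials, let $\val(\Sigma)$ be the valuation of their wedge product.

Let $g_1,\dots,g_n\in\KK[x]$ be a regular sequence of forms of degrees $j_i$. It gives a basis $\{mg^\beta\}$ of $\KK[x]$ as above. Call $(j_1\beta_1,\dots,j_n\beta_n)$ the \emph{position} of $mg^\beta$. Fix $\epsilon_1\geq\dots\geq\epsilon_n>0$, and let
\[
\Delta=\Bigl\{\alpha\in\mathbb R_{\geq0}^n\Bigm|\sum\alpha_i/\epsilon_i\leq1\Bigr\}.
\]
A subset $\Sigma$ of the basis, depending on $q$, is \emph{admissible} if its elements have degree $O(q)$, and it differs in $O(q^{n-1})$ elements from the set of elements with position in $q\Delta$. Since $\#B=j_1\cdots j_n$, we then have $\#\Sigma=q^n\vol\Delta+O(q^{n-1})$.

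The following estimate is modeled on the appearance of the resultant in the DeMarco--Rumely formula for the transfinite diameter \cite{DR}.

\begin{lemma}\label{L:det}
Let $g_k^{(i)}$ be the restriction of $g_k$ to $x_{i+1}=\dots=x_n=0$. Assume that $P_i=\Res(g_1^{(i)},\dots,g_i^{(i)})$ is non-zero for all $i$. Put $\theta_i=\val(P_i)/D_i$, where $P_0=D_0=1$. Then for admissible $\Sigma$,
\[
\val(\Sigma)\leq\frac{q^{n+1}\vol\Delta}{n+1}\sum_{i=1}^n\epsilon_i(\theta_i-\theta_{i-1})+O(q^n).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. For a fixed basis, $\val(\Sigma)$ is independent of the admissible set, up to $O(q^n)$.} There is a constant $C$ such that a basis element of degree $k$ has valuation at least $-C(k+1)$. The same bound holds for the coordinates of a monomial of degree $k$ in this basis, because each $x_a$ acts on the free $\KK[g_1,\dots,g_n]$-module $\KK[x]$ by a fixed matrix. Wedging with a basis element, or contracting with its dual, therefore lowers the valuation by at most $C(k+1)$. So adding or removing one element changes $\val(\Sigma)$ by $O(q)$.

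\smallskip
\emph{Step 2.} For each $i$, choose a homogeneous basis $B_i$ of $\KK[x_1,\dots,x_i]/(g_1^{(i)},\dots,g_i^{(i)})$, with $B_0=\{1\}$ and $B_n=B$. Consider the two bases of $\KK[x]$ defined by
\begin{align*}
\mathcal B_i&:\quad B_i\text{ and the sequence } g_1^{(i)},\dots,g_{i-1}^{(i)},\ g_i^{(i)},\ x_{i+1},\dots,x_n,\\
\mathcal B'_i&:\quad B_{i-1}\text{ and the sequence } g_1^{(i)},\dots,g_{i-1}^{(i)},\ x_i,\ x_{i+1},\dots,x_n .
\end{align*}
Let $\Sigma_i\subset\mathcal B_i$ and $\Sigma_i'\subset\mathcal B_i'$ consist of the elements with position in $q\Delta$. The set $\Sigma_0$ consists of monomials, so $\val(\Sigma_0)=0$. The wedge product of $\Sigma_{i-1}$ is the component of lowest total $x_i$-degree in the wedge product of $\Sigma_i'$. Hence $\val(\Sigma_i')\leq\val(\Sigma_{i-1})$. It remains to prove that
\begin{equation}\label{E:step}
\val(\Sigma_i)=\val(\Sigma_i')+\frac{q^{n+1}\vol\Delta}{n+1}\,\epsilon_i(\theta_i-\theta_{i-1})+O(q^n).
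\end{equation}

\smallskip
\emph{Step 3.} Every element of $\mathcal B_i$ or $\mathcal B_i'$ has the form
\[
\varphi\cdot\prod_{k<i}\bigl(g_k^{(i)}\bigr)^{\beta_k}\prod_{k>i}x_k^{\beta_k}.
\]
Here $\varphi$ runs over one of two homogeneous bases of $G=\KK[x_1,\dots,x_i]/(g_1^{(i)},\dots,g_{i-1}^{(i)})$. Group the elements into blocks according to $l=\deg\varphi$ and the $\beta_k$ with $k\neq i$. The blocks with
\[
(j_1\beta_1,\dots,j_{i-1}\beta_{i-1},\,l,\,\beta_{i+1},\dots,\beta_n)\in q\Delta
\]
form an admissible subset of each basis.

When an element of one basis is expanded in the other, the $\beta_k$ with $k>i$ are unchanged. Those with $k<i$ can only increase, and $l$ decreases so as to preserve the degree. Since $\epsilon_k\geq\epsilon_i$ for $k<i$, the displayed point stays in $q\Delta$. So the two admissible subsets have the same span, and the transition matrix is block triangular. Each diagonal block is the transition matrix between the two bases of $G_l$. Call its determinant $\gamma_l$.

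For large $l$, we have $\dim G_l=D_{i-1}$, and the two bases of $G_{l+j_i}$ are obtained from those of $G_l$ by multiplying by $g_i^{(i)}$ and by $x_i^{j_i}$. Thus $\gamma_{l+j_i}/\gamma_l$ is the determinant of multiplication by $g_i^{(i)}$ on $G/(x_i-1)$. By the Poisson formula \cite[Chapter 13]{GKZ}, it equals $P_i/P_{i-1}^{j_i}$. Therefore
\[
\val(\gamma_l)=l\cdot\dim G_l\cdot(\theta_i-\theta_{i-1})+O(1).
\]
The sum of $l\cdot\dim G_l$ over our blocks is $q^{n+1}\int_\Delta\alpha_i\,d\alpha+O(q^n)$, and $\int_\Delta\alpha_i\,d\alpha=\epsilon_i\vol\Delta/(n+1)$. Together with Step 1, this gives \eqref{E:step}.
\end{proof}

\subsection{Proof of Theorem \ref{T:chow}}
By Lemma \ref{L:basis}, the dimensions of the $M_{q,k}$ are the same at all regular points. So regular points are ordinary. The basis in that lemma is admissible, so its mean degree is $q\sum\epsilon_i/(n+1)+O(1)$. Hence
\begin{equation}\label{E:S}
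(n+1)S(E_p)=\sum_{i=1}^n\epsilon_i=n+\sum_{i=1}^r ia_i=n+\sum_aH_{d_a-1}.
\end{equation}

Given $\mu$, substitute $y_b=t^{\mu_b}\sum_a\lambda_{ab}x_a$, where $(\lambda_{ab})$ is a general complex matrix. The basis of Lemma \ref{L:basis} becomes an admissible set $\Sigma\subset\KK[x]$ with $\val(\Sigma)=w_\mu(M_q(p))$. Moreover, $\theta_i=h_i(\mu)$ for all $i$. Since $\rho_n$ is a constant times $\det^{D_n}$, we have $h_n(\mu)=n\bar\mu$. Lemma \ref{L:det} and summation by parts give
\[
(n+1)w_\mu(p)\leq\sum_{i=1}^n\epsilon_i\bigl(h_i(\mu)-h_{i-1}(\mu)\bigr)=n\bar\mu+\sum_{i=1}^ra_ih_i(\mu).
\]
Subtracting $\bar\mu$ times \eqref{E:S} finishes the proof. \qed

\section{Stability of the polar forms of a general complete intersection}\label{S:general}

In this section, $c$ is fixed and $n$ is large. All error terms depend only on $c$ and $n$. Let $\kappa$ be the number of polar forms of degree at most $3$. Then $g_1,\dots,g_c$ are quadrics, $g_{c+1},\dots,g_\kappa$ are cubics, and $c<\kappa\leq2c$. Each degree from $2$ to $d_c$ occurs at least once and at most $c$ times. Hence
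\begin{equation}\label{E:tail}
a_\kappa\geq\frac16,\qquad\text{and}\qquad \frac1k\leq\sum_{i\geq k}a_i=\frac1{j_k-1}\leq\frac ck\quad\text{for }k\leq r.
\end{equation}
Put $s=\lceil 2n^{2/3}\rceil$, $b=\lceil 3n/4\rceil$, and $\sigma(k)=(c+1)(s+k)$.

\subsection{Conditions that hold at every point}
The dimension counts below use Pukhlikov's projection method \cite{Puk}.

\begin{prop}\label{P:general}
If $X$ is general, then the following hold at every $p\in X$.
\begin{enumerate}
\item The sequence $g_1,\dots,g_r$ is regular.
\item Every non-trivial linear combination of $g_1,\dots,g_c$ has corank at most $2\sqrt n$.
\item For every subspace $U\subset T$ and every $i>c$, the form $g_i$ vanishes on no component of $\{g_{c+1}=\dots=g_{i-1}=0\}\cap U$ of dimension at least $s$.
\item For every subspace $U\subset T$ of dimension $b$, the cone $Z_\kappa\cap U$ has codimension $\kappa$ in $U$, and it is not invariant under translation by any non-zero $e\in U$.
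\end{enumerate}
\end{prop}

\begin{proof}
Fix $p$ in a standard affine chart and fix the linear parts $f_{a,1}$. The map from the remaining coefficients to the tuple $(g_1,\dots,g_r)$ is then a linear surjection. Since $\dim X=n$, it suffices to show that each condition fails in codimension greater than $n$ in the space of tuples. We choose the $g_i$ one at a time. By Noether normalization, vanishing on an irreducible cone of dimension $m$ imposes at least $\binom{m+j-1}{j}$ conditions on forms of degree $j$.

(1) Suppose that regularity first fails at $g_i$, where $i\leq r\leq n-1$. This imposes at least $\binom{n-i+j_i}{j_i}$ conditions. If $i\leq n-2$, then $n-i$ and $j_i$ are both at least $2$, and one of them is at least $n/(2c)$. So the number of conditions exceeds $n$.

If $i=n-1$, then $g_i$ vanishes on a component of the curve $\bP Z_{n-2}$. Let this component span $\bP^k$. Its Hilbert function in degree $j$ is at least $kj+1$. If $k\geq c$, this gives at least $cj_{n-1}+1>n$ conditions. If $k<c$, then all $n-1$ forms vanish on a common curve in some $\bP^{c-1}$. Fix that space. As the forms are added one by one, the dimension of their zero locus in it drops at most $c$ times. At every other step $l$, the form $g_l$ vanishes on a component of positive dimension, which imposes more than $j_l\geq l/c$ conditions. Allowing $\bP^{c-1}$ to vary, we get codimension at least $(n-1-c)^2/(2c)-cn>n$.

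(2) Quadrics of corank greater than $2\sqrt n$ have codimension greater than $2n$. The linear combination depends on $c-1$ parameters.

(3) For fixed $U$, failure imposes at least $\binom{s+2}{3}\geq 4n^2/3$ conditions. The subspace $U$ depends on at most $n^2/4$ parameters.

(4) The pair $(U,e)$ depends on at most $3n^2/16+n$ parameters. We show that, for a fixed pair, failure imposes at least $\binom{b-2c}{2}=(9/32-o(1))n^2$ conditions. This is clear if the codimension is wrong.

Otherwise, let $Y=Z_{\kappa-1}\cap U$, and let $Y'$ be the union of the lines $y+\CC e$ contained in $Y$. This is a closed cone that does not depend on $g_\kappa$. If $Z_\kappa\cap U$ is invariant under $e$, then it lies in $Y'$. If $\dim Y'<\dim Y$, it follows that $g_\kappa$ vanishes on a component of $Y'$ of dimension $b-\kappa$. If $\dim Y'=\dim Y$, then some component of $Y$ is a union of lines $y+\CC e$. On a general such line, $g_\kappa$ is not identically zero. By invariance it has no zeros there, so it is constant. Thus $\partial_eg_\kappa$ vanishes on this component. Since $\partial_e$ maps cubics onto quadrics, both cases give the required number of conditions.
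\end{proof}

\subsection{Bounds for the Chow weights}
Assume conditions (1)--(4). Let $\mu$ be a weighted basis with $\mu_1<\mu_n$. Shifting and rescaling the weights does not affect Theorem \ref{T:general}, so we assume that
\[
\mu_1=0,\qquad\bar\mu=1 .
\]
Write $h_i=h_i(\mu)$. Let $e_1,\dots,e_n$ be the dual basis of $T$, and put
\[
U_m=\langle e_1,\dots,e_m\rangle,\qquad\Lambda=\bigoplus_a t^{\mu_a}\OO e_a\subset T\otimes\KK .
\]
By definition, $D_ih_i\leq\val\rho_i(v_1,\dots,v_i)$ for all $v_1,\dots,v_i\in\Lambda$. Since $\rho_i$ is a form of degree $D_i$ in Pl\"ucker coordinates, we also have
\begin{equation}\label{E:trivial}
h_i\leq\mu_n+\mu_{n-1}+\dots+\mu_{n-i+1}.
\end{equation}

\begin{lemma}\label{L:low}
If $c\leq i\leq r$ and $\sigma(i)\leq n$, then
$\displaystyle h_i\leq c+\sum_{k=c+1}^i\mu_{\sigma(k)}+o(1)$.
\end{lemma}

\begin{proof}
In this proof, ``orthogonal'' and ``isotropic'' refer to all of $g_1,\dots,g_c$ at once.

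We first construct pairwise orthogonal $v_1,\dots,v_c\in\Lambda$ such that
\begin{equation}\label{E:quadrics}
\val\det\bigl(g_a(v_k)\bigr)_{a,k\leq c}\leq 2c+o(1).
\end{equation}
Suppose that we have $v_1,\dots,v_{k-1}$ and a basis $Q_1,\dots,Q_c$ of $\bigoplus_{a\leq c}\OO g_a$, with $Q_a(v_l)=0$ for $l<\min(a,k)$. The vectors of $\Lambda$ orthogonal to $v_1,\dots,v_{k-1}$ form a direct summand $\Lambda'$ of corank at most $c^2$. Choose $a\geq k$ and $v_k\in\Lambda'$ minimizing $\val Q_a(v_k)$, and renumber so that $a=k$.

Put $\varrho=\lceil n-2\sqrt n\rceil$. By (2), the Gram matrix of $Q_k$ in the basis $e_1,\dots,e_n$ has a $\varrho\times\varrho$ minor that is a unit. So in any basis of $\Lambda$, its Gram matrix is integral and has such a minor of valuation at most $2n$. Use a basis that extends a basis of $\Lambda'$. Each term of the minor then contains at least $\varrho-2c^2$ entries from the $\Lambda'$-block. Hence
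\[
\val Q_k(v_k)\leq\frac{2n}{\varrho-2c^2}=2+o(1).
\]
By minimality, we can subtract $\OO$-multiples of $Q_k$ from the later $Q_a$ to make them vanish at $v_k$. After $c$ steps, the matrix $(Q_a(v_k))$ is triangular, and \eqref{E:quadrics} follows.

Next we construct totally isotropic subspaces $W_1\subset W_2\subset\dots\subset W_{s+i-c}$, orthogonal to $v_1,\dots,v_c$, with
\[
\dim W_m=m,\qquad W_m\subset U_{(c+1)(m+c)}\otimes\KK .
\]
Given $W_{m-1}$, consider the vectors of this ambient space that are orthogonal to $W_{m-1}$ and to all $v_k$. They form a space of dimension at least $m+2c$ that contains $W_{m-1}$. Its quotient by $W_{m-1}$ has dimension greater than $c$, so the $c$ quadrics have a common non-trivial zero there. This gives $W_m$.

Let $\overline W_m\subset T$ be the reduction of $W_m\cap(T\otimes\OO)$, and let $Y=\{g_{c+1}=\dots=g_i=0\}$. By (3), $\dim(Y\cap\overline W_m)\leq s$ for all $m\leq s+i-c$. For $k=c+1,\dots,i$, we can therefore choose $\bar w_k\in\overline W_{s+k-c}$ outside the set
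\[
(Y\cap\overline W_{s+k-c})+\langle\bar w_{c+1},\dots,\bar w_{k-1}\rangle .
\]
The $\bar w_k$ are independent, and their span meets $Y$ only at $0$. Lift them to integral vectors $w_k\in W_{s+k-c}$. Then the resultant of $g_{c+1},\dots,g_i$ on $w_{c+1},\dots,w_i$ is a unit.

On $\sum_{k\leq c}x_kv_k+\sum_{k>c}x_kw_k$, the quadric $g_a$ takes the value $\sum_{k\leq c}g_a(v_k)x_k^2$. The resultant of a block triangular system factors \cite[\S5.10]{Jou}, so
\[
\rho_i(v_1,\dots,v_c,w_{c+1},\dots,w_i)=(\text{unit})\cdot\det\bigl(g_a(v_k)\bigr)^{D_i/2}.
\]
Since $t^{\mu_{\sigma(k)}}w_k\in\Lambda$, the lemma follows from \eqref{E:quadrics}.
\end{proof}

The quadrics and cubics together are stable by a margin that is independent of $n$.

\begin{lemma}\label{L:margin}
Let $\eta=1/(12c\cdot6^c)$. Then $h_\kappa\leq\kappa-\eta+o(1)$.
\end{lemma}

\begin{proof}
If $\mu_{\sigma(\kappa)}\leq1-\eta$, this follows from Lemma \ref{L:low}. Suppose not. We have
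\[
(b-\sigma(\kappa))\,\mu_{\sigma(\kappa)}+(n-b+1)\,\mu_b\leq n,
\]
and $\sigma(\kappa)=o(n)$. Therefore $\mu_b\leq1+3\eta+o(1)$.

By (4), the restriction of $\rho_\kappa$ to vectors of $U_b$ is non-zero. A vector $z\in U_b$ lies in $Z_\kappa$ exactly when $\rho_\kappa(z,\cdot,\dots,\cdot)$ vanishes identically on $U_b$. If the restriction involved no $y_1$-coordinate, then $Z_\kappa\cap U_b$ would be invariant under translation by $e_1$, contrary to (4). Since $\mu_1=0$, some monomial of $\rho_\kappa$ has weight at most $(\kappa D_\kappa-1)\mu_b$. Using $D_\kappa\leq6^c$ and $\kappa\leq 2c$, we get
\[
h_\kappa\leq(\kappa-6^{-c})(1+3\eta)+o(1)\leq\kappa-6^{-c}+6c\eta+o(1)\leq\kappa-\eta+o(1).\qedhere
\]
\end{proof}

It remains to check that the forms of higher degree do not use up this margin.

\begin{lemma}\label{L:rest}
We have $\sum_{i>\kappa}a_i(h_i-i)\leq o(1)$.
\end{lemma}

\begin{proof}
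Let $i_0$ be the largest integer with $\sigma(i_0)\leq n/2$, so that $i_0\sim n/(2c+2)$. Define affine functions of the weights by
\[
\ell_i=\sum_{k=c+1}^i(\mu_{\sigma(k)}-1)\quad\text{for }i\leq i_0,\qquad\ell_i=\sum_{k=1}^i(\mu_{n+1-k}-1)\quad\text{for }i>i_0 .
\]
By Lemma \ref{L:low} and \eqref{E:trivial}, we have $h_i-i\leq\ell_i+o(1)$. Since $\sum a_i=1$, it suffices to show that $\ell=\sum_{i>\kappa}a_i\ell_i\leq o(1)$. The normalized weights form a simplex. Its vertices are indexed by $1\leq u\leq n-1$: the first $u$ weights are $0$, and the others are $n/(n-u)$. We bound $\ell$ at each vertex.

Let $k_0$ be the largest integer with $\sigma(k_0)\leq\min(u,n/2)$. The term $\mu_{\sigma(k)}-1$ equals $-1$ for $k\leq k_0$. For $k_0<k\leq i_0$, it equals $u/(n-u)\leq2u/n$. For $i>i_0$, we have
\[
\ell_i=\frac{n}{n-u}\min(i,n-u)-i\leq u .
\]
By \eqref{E:tail}, the positive contributions to $\ell$ therefore add up to at most
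\[
\Pi=\frac{cu}{i_0}+\frac{2u}{n}\sum_{\max(k_0,0)<k\leq i_0}\frac ck .
\]

If $u\leq n^{3/4}$, then $\Pi=O(n^{-1/4}\log n)$, and we are done. Suppose that $u>n^{3/4}$. Then $k_0\geq u/(4c+4)$, so
\[
\Pi=O\Bigl(\frac un\Bigl(1+\log\frac nu\Bigr)\Bigr)=O(1).
\]
If $r\leq k_0$, there are no positive contributions at all. If $r>k_0$, then by \eqref{E:tail} the indices $\kappa<i\leq k_0$ contribute
\[
-\sum_{i=\kappa+1}^{k_0}a_i(i-c)\ \leq\ -\sum_{k=\kappa+1}^{k_0}\ \sum_{i=k}^{k_0}a_i\ \leq\ c-\sum_{k=\kappa+1}^{k_0}\frac1k .
\]
This tends to $-\infty$ with $n$, so $\ell<0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:general}}
Every point is regular by Proposition \ref{P:general}. Among the indices $i\leq\kappa$, only $i=c$ and $i=\kappa$ have $a_i\neq0$. Lemma \ref{L:low} gives $h_c\leq c+o(1)$. Combining this with Lemmas \ref{L:margin} and \ref{L:rest} and with $a_\kappa\geq 1/6$, we obtain
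\[
\sum_{i=1}^ra_i(h_i-i)\leq-\frac{\eta}{6}+o(1).
\]
The error term is independent of the degrees, the point, and the weighted basis. So the sum is negative for all $n\geq n_0(c)$. \qed

\end{document}
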